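# Finite collisionless bodies as sources of Kerr-Newman fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We fill the central region of Kerr-Newman space-time with a smooth rotating body of finite size, leaving the exterior fields exactly unchanged. This is possible for all $M>0$, $a$ and $Q$, provided the body is large compared with $M$ and $a^2/M$. Two descriptions of the matter are established. (i) It is always a medium satisfying the dominant and strong energy conditions. (ii) For $|Q|<M$ it is a gas of particles moving along electro-geodesics, with smooth non-negative distribution functions. In particular, the Kerr metric with any $a/M$ is the exact exterior of a regular, compactly supported solution of the Einstein-Vlasov system.

## 1 Introduction

Every spherical star is surrounded by the Schwarzschild field, but a rotating body is not, in general, surrounded by the Kerr field. Finding ordinary matter that produces the Kerr or Kerr-Newman (K-N) field exactly is an old problem [1,2]. It requires infinitely many multipole moments to take prescribed values.

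**Thin disks** give one answer. They were found for Kerr fields by Bičák and Ledvinka [3] and for K-N fields by Ledvinka, Žofka and Bičák [4], and were analysed further in [5,6]. Pichon and Lynden-Bell [7] constructed warm disks with distribution functions. These sources can be made of freely moving particles. However, they are distributional and extend to infinity, and their field consists of two mutually displaced pieces of the original space-time.

**Finite interiors** have been obtained by choosing a metric and reading off its energy-momentum tensor [1,8,9,10]. Some of them satisfy energy conditions for a range of parameters [8,9], but their stresses are not derived from equations of motion for the matter.

**Collisionless matter** does obey such equations. Finite rotating solutions were proved to exist by Andréasson, Kunze and Rein [11] and, with charge, by Thaller [12]; see [13] for a review. Their exterior fields cannot be prescribed. We know of no earlier proof that a finite regular body governed by a closed system of matter equations can have a Kerr field with $a\ne0$ as its exact exterior.

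A collisionless species of specific charge $q_c$ is described by a function $f\ge0$ of position and four-velocity which is constant along electro-geodesics. In an orthonormal frame it contributes
$$T^{\mu\nu}=\int f\,u^\mu u^\nu\,\frac{d^3u}{u^0},\qquad J^\mu=q_c\int f\,u^\mu\,\frac{d^3u}{u^0}$$
to the sources of the Einstein-Maxwell equations.

**Theorem.** *For each real $q$ there is a constant $K$ with the following property. Let $M>0$, $Q=qM$, $a\in\mathbb R$ and $\ell\ge K\max(M,a^2/M)$. Then there is a $C^\infty$ stationary axisymmetric metric and Maxwell field on $\mathbb R\times\mathbb R^3$ which coincide with the K-N fields $(M,a,Q)$ outside a body of Weyl radius less than $6\ell/5$, and such that:*

*(i) The matter satisfies the dominant and strong energy conditions.*

*(ii) If $|q|<1$, the matter is collisionless, with $C^\infty$, non-negative, compactly supported distribution functions. For $Q=0$ there is one neutral species and no Maxwell field. For $Q\ne0$ there is in addition one charged species. Its specific charge may be any $q_c$ of the sign of $q$ with $|q|<|q_c|<1/|q|$, and $K$ then depends also on $q_c$.*

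We construct the fields first and the particles afterwards. The fields come from a substitution $z^2\to z^2+D$, a variant of the device of Miyamoto and Nagai [14] (see [15] for relativistic thick disks). Here $D$ varies and vanishes outside the body.

The particles are found by an inversion inspired by the Newtonian ones of Lynden-Bell [16] and Hunter and Qian [17]. Such inversions need analytic data, which a finite body does not supply. We avoid this difficulty by making the fields analytic *along* a family of slightly oblate surfaces and merely smooth *across* them. The inversion then becomes a Volterra equation, solved by Ovsyannikov's method of shrinking discs [18].

## 2 Kerr-Newman Fields

### 2.1 Field equations

We add one function $N$ to the Weyl-Papapetrou line element:
$$ds^2=e^{-2\nu}\gamma-e^{2\nu}(dt+A\,d\varphi)^2,\qquad \gamma=e^{2\zeta}(d\varrho^2+N^2dz^2)+\varrho^2d\varphi^2 .\tag{1}$$
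The electromagnetic potential is $-\Phi\,(dt+A\,d\varphi)+B\,d\varphi$. All functions depend on $\varrho,z$ only. The Einstein-Maxwell equations define the current $J^\mu$ and the matter tensor $T^{\mu\nu}$, which excludes the Maxwell stresses.

Indices $0,1$ refer to the coframe $e^\nu(dt+A\,d\varphi)$, $\varrho e^{-\nu}d\varphi$. The symmetry $(t,\varphi)\to(-t,-\varphi)$ removes the meridional current and all mixed components between this plane and the meridional one.

Put $\mathcal B=dB-\Phi\,dA$ and
$$\mathcal Q=2\,d\nu^2-\frac{e^{4\nu}}{2\varrho^2}\,dA^2-2e^{-2\nu}d\Phi^2+\frac{2e^{2\nu}}{\varrho^2}\,\mathcal B^2 .$$
The standard stationary reduction [19, ch. 18] turns the Einstein-Maxwell Lagrangian into $\sqrt\gamma\,(R_\gamma-\mathrm{tr}_\gamma\mathcal Q)$. The trace-free meridional part of $8\pi T$ is that of $\mathrm{Ric}_\gamma-\mathcal Q$. Hence the meridional stress is an isotropic pressure $p$ exactly when
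$$\zeta_{,z}=\varrho\,\mathcal Q_{\varrho z},\qquad 2\zeta_{,\varrho}+N_{,\varrho}/N=\varrho\,(\mathcal Q_{\varrho\varrho}-N^{-2}\mathcal Q_{zz}).\tag{2}$$

Assume (2) and set $\mu=T^{00}+T^{11}+2p$. Varying $\nu,A,\Phi,B$ gives, with all operations referring to $\gamma$,
$$\begin{aligned}
4\pi\mu&=e^{2\nu}\big[\Delta\nu+\tfrac12e^{4\nu}\varrho^{-2}|dA|^2-e^{-2\nu}|d\Phi|^2-e^{2\nu}\varrho^{-2}|\mathcal B|^2\big],\\
16\pi T^{01}&=-\varrho\,\mathrm{div}(e^{4\nu}\varrho^{-2}dA)-4e^{2\nu}\varrho^{-1}\langle\mathcal B,d\Phi\rangle,\\
4\pi J^0&=-e^{3\nu}\big[\mathrm{div}(e^{-2\nu}d\Phi)-e^{2\nu}\varrho^{-2}\langle\mathcal B,dA\rangle\big],\\
4\pi J^1&=-\varrho\,e^{\nu}\,\mathrm{div}(e^{2\nu}\varrho^{-2}\mathcal B).
\end{aligned}\tag{3}$$
The conservation law $\nabla_\beta T^{\alpha\beta}=F^{\alpha\beta}J_\beta$ reads
$$e^{2\nu}d(e^{-2\nu}p)-(T^{11}-p)\frac{d\varrho}{\varrho}=-\mu\,d\nu-\frac{e^{2\nu}}{\varrho}T^{01}dA-e^{-\nu}J^0d\Phi+\frac{e^\nu}{\varrho}J^1\mathcal B.\tag{4}$$
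For a finite body, the $z$-component of (4) determines $p$, and the $\varrho$-component then determines $T^{11}$. Thus *the four sources (3) determine the whole matter tensor*.

The K-N fields have $N=1$. Let $r_B,\vartheta$ be Boyer-Lindquist coordinates, and put
$$k=M^2-a^2-Q^2,\qquad \Delta_B=(r_B-M)^2-k,\qquad \Sigma=r_B^2+a^2\cos^2\vartheta .$$
Then
$$e^{2\nu}=1-\frac{2Mr_B-Q^2}{\Sigma},\qquad A=a(e^{-2\nu}-1)\sin^2\vartheta,\qquad e^{2\zeta}=\frac{\Delta_B-a^2\sin^2\vartheta}{\Delta_B+k\sin^2\vartheta},$$
$$\Phi=Qr_B/\Sigma,\qquad B=a\,\Phi\,e^{-2\nu}\sin^2\vartheta .$$
With $r^2=\varrho^2+z^2$, the coordinates are related by
$$\sin^2\vartheta=\varrho^2/\Delta_B,\qquad 2(r_B-M)^2=r^2+k+\sqrt{(r^2+k)^2-4kz^2}.$$

We use $\ell$ as the unit of length and write
$$M=\eta^2,\quad a=\alpha\eta,\qquad \nu=-\eta^2U,\quad\Phi=\eta^2W,\quad A=\eta^3\varrho^2\omega,\quad B=\eta^3\varrho^2\chi .\tag{5}$$
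The hypothesis on $\ell$ says that $\eta$ and $\alpha$ are small.

Put $X=\varrho^2$ and $Z=z^2$. The formulas show that $U,W,\omega,\chi$ and $\zeta/X$ are holomorphic in $(X,Z,\eta,\alpha)$ on any compact set with $\mathrm{Re}(X+Z)>0$, once $\eta,\alpha$ are small. At $\eta=\alpha=0$ we have $U=1/r$, $W=q/r$ and $\omega=\chi=\zeta=0$.

### 2.2 Filling the central region

We start from a Newtonian sphere. Let $w(y)=c\,e^{-\tau/y}$ for $y>0$ and $w=0$ otherwise. Define $\rho_0$ by $\rho_0''=w$ and $\rho_0=0$ for $y\le0$. Consider the regular radial solution of $\Delta y=-4\pi\rho_0(y)$ with a given positive central value.

For $\tau=0$ this is the Lane-Emden equation of index 2, whose solution crosses zero at a finite radius with non-zero slope [20]. By continuity the same holds for some small $\tau>0$. After rescaling $r$ and $y$, which changes only the constants, we have
$$y=1/r-1\qquad (r\ge1).$$

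The function $y$ has negative derivative with respect to $r^2$, and is analytic in $r^2$ near the centre, where $y=y_c$. Its inverse $r^2=h(y)$ is therefore smooth, with $h'<0$, on an interval $I=[-\tfrac14,s_1]$ with $s_1>y_c$. It satisfies
$$4hh''=6h'^2+4\pi\rho_0h'^3 .$$

Put $D(s)=(1+s)^{-2}-h(s)$. This vanishes for $s\le0$, and
$$|D^{(j)}(s)|\le Cw(s),\qquad 0\le j\le4 .\tag{6}$$
To see this, note that $(1+s)^{-2}$ solves the equation for $h$ with $\rho_0=0$. Near $s=0$ we thus have $D''=c_1D+c_2D'+c_3\rho_0$ with smooth coefficients. Since $w$ is non-decreasing, $\rho_0,\rho_0'\le Cw$. Gronwall's inequality and two differentiations give (6) near $s=0$. For $s$ bounded away from $0$ it holds because $w>0$.

Now take a small $\Omega>0$, put $x=\Omega\varrho$, and define $s(\varrho,z)$ by
$$r^2=H(s,x):=(1+s-x^2/2)^{-2}-D(s).\tag{7}$$
Fix $s_2\in(y_c,s_1)$. Choose $x_0\le\frac12$ so that $\mathrm{Re}\,H_{,s}<0$ on $I$ and $\mathrm{Re}\,H(s_2,x)<0$ for complex $|x|\le x_0$.

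For small $\Omega$, equation (7) defines $s\in[-\frac14,s_2]$ as a smooth function of $(X,Z)$ on the ball $r\le6/5$, with $s<0$ near its boundary. The body will be the region $s>0$. Inside the ball we set
$$(U,W,\omega,\chi)(X,Z)=(U,W,\omega,\chi)_{\rm KN}\big(X,\,Z+D(s)\big),\tag{8}$$
and we determine $\zeta$ and $N$ from (2). Outside the ball we keep the K-N fields.

By (7), the potentials (8), regarded as functions of $(s,x)$, do not depend on $D$. At $\eta=\alpha=0$ they are
$$U=1+s-x^2/2,\qquad W=qU,\qquad\omega=\chi=0 .\tag{9}$$

Call a function *regular* if it is smooth in $s\in I$, holomorphic in $x^2$ for $|x|\le x_0$, holomorphic in $(\eta,\alpha)$ near $0$, and real for real arguments. The neighbourhood in $(\eta,\alpha)$ may depend on $\Omega$. We may shrink $x_0$ finitely often, by amounts independent of $\Omega$. The potentials (8) are regular, and regular functions define smooth functions on the ball.

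Let $\mathcal I_m$ be the class of regular functions whose $s$-derivatives of order at most $m$ are $O(w(s))$, with constants that may depend on $\Omega$. This class is preserved by $\partial_X$ at fixed $s$ and by multiplication by regular functions. Differentiation in $s$ lowers $m$ by one, and integration from $s=0$ raises it by one. Functions in $\mathcal I_2$ are $O(\rho_0)$.

**Lemma 1.** *For small $\Omega$, and then small $\eta,\alpha$, equations (2) have a solution with $\zeta/X$ and $N$ regular which equals the K-N solution for $s\le0$. Put*
$$n^T=(\mu/\eta^2,\;T^{01}/\eta^3),\qquad n^J=(J^0/\eta^2,\;J^1/\eta^3).$$
*The first components, and the second components divided by $x$, belong to $\mathcal I_2$. There is a constant $C_0$ such that, given $\delta>0$, for all small $\Omega$ and then all small $\eta,\alpha$,*
$$|\partial_s^2n^T-(w,0)|+|\partial_s^2n^J-q(w,0)|\le(\delta+C_0|x|^2)\,w(s)\tag{10}$$
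*for $s\in I$ and complex $|x|\le x_0$.*

*Proof.* In the coordinates $(s,X)$ we have $Z=H-X$ and
$$\partial_Z=H_{,s}^{-1}\partial_s,\qquad\partial_X|_Z=\partial_X|_s+(1-H_{,X})\,\partial_Z .$$
A hat will denote the K-N version of a quantity, that is, its value at the same $(s,x)$ when $D\equiv0$. By (6), $Z$ and the coefficients of these operators differ from their hatted versions by elements of $\mathcal I_3$.

By (5), the quantities $\mathcal Q_{\varrho\varrho}$, $\mathcal Q_{zz}$ and $\mathcal Q_{\varrho z}/(\varrho z)$ are regular and $O(\eta^4)$. They differ from their hatted versions by elements of $\mathcal I_3$. Equations (2) become
$$\partial_Z\zeta=\tfrac12X\,\frac{\mathcal Q_{\varrho z}}{\varrho z},\qquad \partial_X|_Z\,N^2=(\mathcal Q_{\varrho\varrho}-4\partial_X|_Z\,\zeta)N^2-\mathcal Q_{zz}.$$
The hatted equations are solved by $\hat\zeta$ and $\hat N=1$.

Integrating the first equation in $s$ at fixed $X$ gives $\zeta-\hat\zeta\in X\mathcal I_4$. The second is then a linear ordinary differential equation for $N^2-1$, with inhomogeneity in $\mathcal I_3$, along the curves $x^2-\Omega^2H(s,x)={\rm const}$. These curves are parametrized by $s$, and $x^2$ changes along them by only $O(\Omega^2)$. They therefore reach $s=0$ within a slightly larger disc. Integration and Cauchy's estimates give $N^2-1\in\mathcal I_4$. Also $N=1$ at $\eta=0$, so $N$ does not vanish.

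Insert (5) into (3). The quantities $\mu/\eta^2$, $J^0/\eta^2$, $T^{01}/(\eta^3\varrho)$ and $J^1/(\eta^3\varrho)$ are regular. They involve $\zeta$ only through a factor $e^{-2\zeta}$, at most one derivative of $N$, and at most two derivatives of the potentials. Their hatted versions vanish, so they lie in $\mathcal I_2$. By Schwarz's lemma, their second $s$-derivatives differ from those at $\eta=\alpha=0$ by $O(|\eta|+|\alpha|)\,w$.

At $\eta=\alpha=0$ we have $n^T=(m,0)$ and $n^J=q(m,0)$, where $4\pi m=-\Delta U$ with the flat Laplacian. In the variables $u=r^2$ and $x$,
$$\Delta=(4u\,\partial_u^2+6\,\partial_u+4x\,\partial_x\partial_u)+\Omega^2(\partial_x^2+x^{-1}\partial_x).$$
By (7) and (9), $U(u,x)$ is independent of $\Omega$. It equals $u^{-1/2}$ when $D\equiv0$, and it equals $1+y$ when $x=0$. Hence $m=m_0+\Omega^2m_1$, where $m_0,m_1\in\mathcal I_2$ are independent of $\Omega$ and $m_0(s,0)=\rho_0(s)$.

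Since $m_0$ is even in $x$, Schwarz's lemma gives $|\partial_s^2m-w|\le C(|x|^2+\Omega^2)w$ with $C$ independent of $\Omega$. This proves (10). ∎

The functions $\zeta$, $A$ and $B$ are $\varrho^2$ times smooth functions of $(X,Z)$. The metric and the Maxwell field are therefore smooth on the axis as well. They are exactly K-N outside the body.

### 2.3 The first model: proof of (i)

In the body $|x|\le2\Omega$. Integrating (10) twice, with $\delta$ and $\Omega$ small, gives
$$\mu\ge\tfrac12\eta^2\rho_0(s),\qquad T^{01}=O(\eta^3\rho_0).$$
The $z$-component of (4) gives $\partial_Z(e^{-2\nu}p)\in\eta^4\mathcal I_2$, so $p\in\eta^4\mathcal I_3$. The $\varrho$-component then gives $T^{11}\in\eta^4\mathcal I_2$.

For small $\eta$ we thus have $T^{00}\ge\frac14\eta^2\rho_0$, while every other frame component is $O(\eta)\,T^{00}$, uniformly up to the surface. The dominant and strong energy conditions follow. ∎

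## 3 Collisionless Particles

### 3.1 An inversion lemma

Put $v_0=4\sqrt{1+s_1}$. We consider an effective potential $V(s,x,v)$ and a pair of weights $P=(P_0,P_1)(s,x,E,v)$. They are smooth in $s\in I$, holomorphic for $|x|\le x_0$, $|v|\le4v_0$, $|E|\le v_0^2$, and real for real arguments. Under $(x,v)\to(-x,-v)$, the functions $V$ and $P_0$ are even and $P_1$ is odd.

We call $V$ and $P$ *$\delta$-close* if, together with their first two $s$-derivatives, they differ by at most $\delta$ from the model
$$V=-s+\tfrac12(x^2+v^2),\qquad P=(1,v).\tag{11}$$

A *$(C_0,\delta)$-datum* is a pair $n=(n_0,n_1)(s,x)$ that is smooth in $s\in I$, holomorphic on a disc in $x$, and real for real $x$. We require that $n_0$ be even in $x$, that $n_1$ be odd, that both vanish for $s\le0$, and that
$$|\partial_s^2n-(w,0)|\le(\delta+C_0|x|^2)\,w .$$

For a function $G(E,L)$ define the moments
$$\mathcal M_P[G](s,x)=\int_{-v_0}^{v_0}dv\int_{E>V(s,x,v)}G(E,xv)\,P(s,x,E,v)\,dE .$$

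**Lemma 2.** *Given $x_0$ and $C_0$, there are $x_1,\delta_1,C_1>0$ with the following property. Let $\delta\le\delta_1$, let $V,P$ be $\delta$-close, and let $n$ be a $(C_0,\delta)$-datum on $|x|\le x_0$. Then there is a smooth $G\ge0$, vanishing for $E\ge1$, such that for real $|x|\le x_1$ and $s\le s_2$:*

*(a) $\mathcal M_P[G]=n$, and $G(E,xv)=0$ whenever $|v|\le v_0$ and $E\ge V(0,x,v)$.*

*(b) For any other $\delta$-close weights $\tilde P$, the moments $\mathcal M_{\tilde P}[G]$ agree with a $(C_1,C_1\delta)$-datum on the complex disc $|x|\le x_1$.*

*Proof.* Constants depend only on $x_0$, $C_0$, $s_1$ and $w$.

**Step 1: normal form.** The critical points of $V$ on the curves $xv=L$ solve $xV_{,x}-vV_{,v}=0$. By parity, putting $v=xt$ and dividing by $x^2$ gives a holomorphic equation $1-t^2+O(\delta)=0$. Its roots are $t_\pm(s,x^2)=\pm1+O(\delta)$.

On the curves $v=xt_\pm$, the quantity $L=x^2t_\pm$ is an invertible function of $x^2$. The critical values of $V$ are therefore holomorphic functions
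$$c_\pm(s,L)=-s\pm L+O(\delta),\qquad |L|\le x_0^2/8,$$
with $\partial_sc_\pm=-1+O(\delta)$. They agree at $L=0$, so
$$|c_+-c_-|\le3|L|.\tag{12}$$

Let $x_*=x_0^2/(32v_0)$. For $|x|\le x_*$ and $|v|\le4v_0$, put
$$\Gamma_\pm(s,x,v)=2V-2c_\pm(s,xv)=(v\mp x)^2+O(\delta).$$
On $v=xt_\pm$ we have $dV=c_{\pm,L}\,d(xv)$, so $\Gamma_\pm$ vanishes there to second order. The maximum principle gives $\Gamma_\pm=(v-xt_\pm)^2(1+O(\delta))$. Hence $\Gamma_\pm=b_\pm^2$, where $b_\pm=v\mp x+O(\delta)$ is holomorphic, real and odd.

The map $(x,v)\mapsto(b_+,b_-)$ is close to a linear isomorphism. It has a holomorphic inverse on $\mathfrak B(x_*)$, where
$$\mathfrak B(R)=\{\beta=(\beta_+,\beta_-):\ |\beta_--\beta_+|\le R,\ \ |\beta_-+\beta_+|\le4v_0\}.$$
Let $\xi(s,\beta)$ be the $x$-component of the inverse. It is real and odd. Since $b_+=b_-$ at $x=0$, it vanishes for $\beta_+=\beta_-$, and so
$$\xi=(\beta_--\beta_+)\big(\tfrac12+O(\delta)\big).$$

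**Step 2: a Volterra equation.** The unknown is a pair $\psi=(\psi_0,\psi_1)(s',x)$, with $\psi_0$ even and $\psi_1$ odd in $x$. With $\xi=\xi(s',\beta)$, define
$$\mathcal G(s',\beta)=\frac{a_+}{\beta_+}+\frac{a_-}{\beta_-},\qquad a_\pm=\tfrac12\psi_0(s',\xi)\pm\frac{\psi_1(s',\xi)}{\beta_--\beta_+}.\tag{13}$$
The functions $a_\pm$ are holomorphic and even in $\beta$.

For $s'\le\sigma$, $|v|=v_0$ and $|x|\le R_0$, with $R_0$ small, set
$$\beta_\pm=v\,\big[\,2\big(V(\sigma,x,v)-c_\pm(s',xv)\big)/v^2\,\big]^{1/2}.\tag{14}$$
The bracket lies within $\frac14$ of $1$ by the choice of $v_0$, and (12) gives $|\beta_--\beta_+|\le6|x|$.

The point $x'=\xi(s',\beta)$ equals $x$ when $\sigma=s'$, because then $\beta_\pm=b_\pm$. It vanishes when $x=0$. By Schwarz's lemma there is a constant $k_1$ with
$$|\partial_\sigma x'|\le k_1|x|,\qquad |x'|\le|x|\,e^{k_1(\sigma-s')}.\tag{15}$$

Define a linear operator on $\psi(s',\cdot)$ by
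$$\mathcal K(s,\sigma,s')\psi=\frac1{2\pi i}\oint_{|v|=v_0}\big(-V_{,\sigma}(\sigma,x,v)\big)\,P\big(s,x,V(\sigma,x,v),v\big)\,\mathcal G(s',\beta)\,dv .$$
It preserves reality and the parities. We solve
$$n(s)=\int_0^sds'\int_{s'}^sd\sigma\;\mathcal K(s,\sigma,s')\,\psi(s').\tag{16}$$
Differentiating twice gives the equivalent equation
$$\partial_s^2n=\mathcal K_0(s)\psi(s)+\int_0^s\mathcal K_1(s,s')\psi(s')\,ds',\tag{17}$$
where
$$\mathcal K_0=\mathcal K(s,s,s),\qquad \mathcal K_1=(2\partial_s\mathcal K+\partial_\sigma\mathcal K)|_{\sigma=s}+\int_{s'}^s\partial_s^2\mathcal K\,d\sigma .$$

Two residue computations in the model (11) control these operators.

- At $\sigma=s'$ we have $x'=x$, so $\mathcal K_0$ is multiplication by a matrix. In the model $\mathcal G=(v\psi_0+\psi_1)/(v^2-x^2)$, and this matrix is the identity. In general, therefore, $\mathcal K_0=1+O(\delta)$.
- For the constant pair $\psi=(1,0)$, the model gives $\mathcal G=v^{-1}+O(v^{-3})$ at infinity, so $\mathcal K\psi=(1,0)$ for all $\sigma,s'$. In general, therefore, $\mathcal K_1(1,0)=O(\delta)$.

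Let $\|\cdot\|_R$ be the supremum on $|x|\le R$. The operator $\mathcal K_1$ involves only $\psi(x')$ and $\psi_{,x}(x')\,\partial_\sigma x'$. By (15) and Cauchy's estimate, for every $\epsilon>0$,
$$\|\mathcal K_0^{-1}\mathcal K_1(s,s')\psi\|_R\le C(1+1/\epsilon)\,\|\psi\|_{R\exp(k_1(s-s')+\epsilon)},\tag{18}$$
as long as the last radius is at most $R_0$. The constant $C$ does not depend on $R$.

We solve (17) by iteration, for a general left side $g$. In the $j$-th iterate use (18) with $\epsilon=l/j$, where $l=2eCs_1$. The iterate is then bounded by a constant times
$$C^j(1+j/l)^js_1^j/j!\;\le\;e^l\,2^{-j}.$$
The series therefore converges on $\mathcal O=\{|x|e^{k_1s+l}<R_0\}$. With $\Lambda=e^{k_1s_1+l}$, its sum satisfies
$$\|\psi(s)\|_R\le C'\sup_{s'\le s}\|g(s')\|_{\Lambda R},\qquad R<R_0/\Lambda .\tag{19}$$

The solution is continuous, holomorphic in $x$, and zero for $s\le0$. By (15), the right side of (17) at a point of $\mathcal O$ uses only points of $\mathcal O$. If $\psi$ has $j$ continuous $s$-derivatives there, so do all its $x$-derivatives. The integral in (17) then has $j+1$, and hence so does $\psi$. Thus $\psi$ is smooth.

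The difference $\psi-(w,0)$ solves (17) with a left side that is $O\big((\delta+|x|^2)w\big)$. Since $w$ is non-decreasing, (19) gives
$$|\psi-(w,0)|\le C(\delta+|x|^2)\,w(s),\qquad |x|<R_0/\Lambda.\tag{20}$$

If $P$ is replaced by $\tilde P$ on the right side of (16), the same bounds show that the result is a $(C_1,C_1\delta)$-datum on a smaller fixed disc.

**Step 3: a smooth non-negative $G$.** By (20) and Schwarz's lemma for $\psi_1$, on $\mathfrak B(R)$ we have $|a_\pm-w/2|\le C(\delta+R^2)w/R$. Fix a small $R$, and then $\delta_1\le R^2$, so that
$$|a_\pm(s',\beta)-w(s')/2|\le w(s')/4\qquad\text{on }\mathfrak B(R).\tag{21}$$

For real $E\ge-s_1-2$ and $|L|\le R^2/50$, put $y_\pm=2(c_\pm(s',L)-E)$. We define $G_{s'}(E,L)$ as $-\pi^{-1}\mathrm{Im}\,\mathcal G(s',\beta)$, where $\beta_\pm^2=-y_\pm$ and $\mathrm{Im}\,\beta_\pm\ge0$. By (12), $|y_+-y_-|<R^2/8$. The following three open cases therefore cover all possibilities, and they make the definition precise.

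1. Both $y_\pm<0$. Then $\beta$ is real and $G_{s'}=0$.

2. Both $y_\pm>0$. Then $\beta=(i\sqrt{y_+},i\sqrt{y_-})$ lies in $\mathfrak B(R)$. The $a_\pm$ are real there because they are even. So $\pi G_{s'}=\sum_\pm a_\pm y_\pm^{-1/2}\ge0$.

3. Both $|y_\pm|<R^2/4$. On $|\beta_\pm|\le R/2$ write $a_\pm=a'_\pm+\beta_+\beta_-a''_\pm$, where $a'_\pm$ and $a''_\pm$ are holomorphic functions of $(\beta_+^2,\beta_-^2)$ with real coefficients. Then
$$\mathcal G=\sum_\pm\frac{a'_\pm+\beta_\pm^2a''_\mp}{\beta_\pm},\qquad \pi G_{s'}=\sum_\pm(a'_\pm-y_\pm a''_\mp)\,\Theta(y_\pm)\,y_\pm^{-1/2},$$
where $\Theta$ is the step function. The signs of the real roots play no role. By (21), $a'_\pm\ge w/4$, and the maximum principle gives $|a''_\pm|\le w/R^2$. Again $G_{s'}\ge0$.

Choose a smooth $\theta\ge0$ equal to $1$ for $s'\le s_2$ and to $0$ near $s_1$, and set
$$G(E,L)=\int_I\theta(s')\,G_{s'}(E,L)\,ds' .$$
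To see that $G$ is smooth, use a partition of unity subordinate to the three cases. In the first two, the integrand is smooth. In the third, take $y_\pm$ as the integration variable in the corresponding term, which is allowed because $\partial_{s'}y_\pm\ne0$. The singular factor then no longer depends on $(E,L)$.

Clearly $G=0$ for $E\ge1$. We extend $G$ to the plane by a non-negative cutoff equal to $1$ for $E\ge-s_1-1$ and $|L|\le R^2/100$. We take $x_1\le R^2/(100v_0)$.

**Step 4: the moments of $G$.** Let $x$ be real with $|x|\le x_1$, and let $\sigma>s'$. Consider
$$v\mapsto2\big(V(\sigma,x,v)-c_\pm(s',xv)\big).$$
By Rouché's theorem this function has two zeros in $|v|<v_0$. It is positive at $v=\pm v_0$. It is negative at $v=xt_\pm(s',x^2)$, because $V$ decreases with $s$. The zeros are thus real and simple.

So $\beta_\pm$ in (14) extends to the disc slit between these zeros. Its boundary values from above are negative to the left of the slit, positive imaginary on it, and positive to the right.

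We check that $\beta\in\mathfrak B(R)$ on the upper half-disc. By the maximum principle it suffices to check the boundary, where $|\beta_\pm|\le2v_0$. There are two kinds of boundary points.

- At points between two disjoint slits, $v$ lies between $xt_-$ and $xt_+$. Hence $0\le\beta_\pm^2\le\Gamma_\pm(s',x,v)\le9x^2$.
- At all other points $|\beta_--\beta_+|\le|\beta_-+\beta_+|$. Hence $|\beta_--\beta_+|^2\le6|x|v_0$ by (12).

In both cases $|\beta_--\beta_+|\le R$.

Consequently $\mathcal G$ is holomorphic off the slits. It takes conjugate values at conjugate points and has at most inverse square root singularities. Collapsing the contour onto the real axis gives
$$\mathcal K(s,\sigma,s')\psi=\int_{-v_0}^{v_0}(-V_{,\sigma})\,P\;G_{s'}\big(V(\sigma,x,v),xv\big)\,dv .\tag{22}$$

Finally, $G_{s'}(E,xv)=0$ for $E>V(s',x,v)$, since $\Gamma_\pm\ge0$ at real points. This proves the support statement in (a). It also shows that only $0<s'<s$ and $V(s,x,v)<E<V(s',x,v)$ contribute to $\mathcal M_P[G](s,x)$.

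Substitute $E=V(\sigma,x,v)$ and use (22). Then $\mathcal M_P[G]$ equals the right side of (16), which proves (a). The same identity for $\tilde P$, together with the last statement of Step 2, proves (b). ∎

### 3.2 The second model: proof of (ii)

Consider a species of specific charge $q_c$ in the fields of Section 2.2, and put $\kappa=1-qq_c>0$. The neutral species has $q_c=0$ and $\kappa=1$. The quantities
$$\mathcal E=e^\nu u^0+q_c\Phi,\qquad\mathcal L=\varrho e^{-\nu}u^1+q_cB-A\mathcal E$$
are conserved along electro-geodesics. Define $E$, $L$ and $v$ by
$$\mathcal E=1+\eta^2\kappa(E-1),\qquad \mathcal L=\eta\sqrt\kappa\,L/\Omega,\qquad L=xv .$$
Solving for the velocity components gives
$$u^0=e^{-\nu}(\mathcal E-q_c\Phi),\qquad u^1=e^\nu\big[\eta\sqrt\kappa\,v+\eta^3\varrho\,(\omega\mathcal E-q_c\chi)\big].$$
After integration over the direction of the meridional velocity,
$$d^3u/u^0=2\pi\,du^0du^1=2\pi\eta^3\kappa^{3/2}\,dE\,dv .\tag{23}$$

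The squared meridional velocity is $(u^0)^2-1-(u^1)^2$. Divided by $2\eta^2\kappa$, it is holomorphic at $\eta=0$. By (9) it equals
$$E+s-\tfrac12(x^2+v^2)\qquad\text{at }\eta=\alpha=0 .$$
Its zero therefore defines a function $E=V(s,x,v)$. For small $\eta,\alpha$, the allowed states with $E<1$ are exactly those with $V\le E<1$ and $|v|<v_0$.

We use the weights
$$P^J=\Big(u^0,\ \frac{u^1}{\eta\sqrt\kappa}\Big),\qquad P^T=\Big(2(u^0)^2-1,\ \frac{u^0u^1}{\eta\sqrt\kappa}\Big).$$
The functions $V$, $P^J$ and $P^T$ have the required parities and reduce to (11) at $\eta=\alpha=0$. For any fixed $\Omega$ and $\delta$ they are thus $\delta$-close once $\eta,\alpha$ are small.

By (23), the distribution $f=\lambda\,G(E,L)/(2\pi\eta\kappa^{3/2})$, with a constant $\lambda>0$, contributes
$$q_c\lambda\,S\,\mathcal M_{P^J}[G]\ \text{ to }n^J,\qquad \lambda\,S\,\mathcal M_{P^T}[G]\ \text{ to }n^T,\qquad S=\mathrm{diag}(1,\sqrt\kappa).$$

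*The charged species.* Let $q\neq0$ and $\lambda=q/q_c\in(0,1)$. By (10), $q^{-1}S^{-1}n^J$ is a $(C,C\delta)$-datum. Lemma 2(a) gives $G_c\ge0$ that reproduces the current exactly.

*The neutral species.* By (10) and Lemma 2(b), the remainder
$$(1-\lambda)^{-1}\big(n^T-\lambda\,S\,\mathcal M_{P^T}[G_c]\big)$$
is a $(C',C'\delta)$-datum on a smaller disc. Apply Lemma 2 again, now with the neutral $V$ and $P^T$. It gives $G_n\ge0$ such that $f_n=(1-\lambda)G_n/(2\pi\eta)$ supplies the rest of $\mu$ and $T^{01}$ for $|x|\le x_2$, with some $x_2>0$. If $q=0$, the Maxwell field vanishes and only this step is needed, with $\lambda=0$.

*Order of the choices.* The radius $x_2$ and the admissible size of $\delta$ do not depend on $\Omega$, $\eta$ or $\alpha$. We fix $\delta$ first. Next we fix $\Omega\le x_2/2$, small enough for Lemma 1, so that the whole ball $r\le6/5$ lies in $|x|\le x_2$. Last, we take $\eta$ and $\alpha$ small, which fixes $K$.

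In the ball, both distributions are smooth functions of conserved quantities, so they solve the Vlasov equations. They vanish for $E\ge1$, and by Lemma 2(a) they vanish wherever $s\le0$. Their extensions by zero are therefore smooth, compactly supported solutions on the whole space-time.

The particles' current is $J^\mu$, so Maxwell's equations hold. Their energy-momentum tensor has isotropic meridional pressure and no mixed components, because $f$ is independent of the direction of the meridional velocity. It satisfies (4), as a consequence of the Vlasov equations. It also vanishes outside the body and has the prescribed $\mu$ and $T^{01}$.

By the observation following (4), this tensor equals $T^{\mu\nu}$. All of Einstein's equations hold. ∎

## 4 Properties of the bodies

With units restored, the surface of the body is
$$\sqrt{\varrho^2+z^2}\,\Big(1-\frac{\Omega^2\varrho^2}{2\ell^2}\Big)=\ell .$$
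The fields are $C^\infty$ across it, so there is no surface layer. By the proof of Lemma 1, the central mass and charge densities are
$$\epsilon_c=\frac M{\ell^3}\big[\rho_0(y_c)+O(\Omega^2)+o(1)\big],\qquad \sigma_c=\frac Q{\ell^3}\big[\rho_0(y_c)+O(\Omega^2)+o(1)\big],$$
where $o(1)$ refers to $\ell\to\infty$. To leading order the charged species carries the fraction $q/q_c$ of the mass.

The exterior contains a full neighbourhood of spatial infinity. All gravitational and electromagnetic multipole moments of the body are therefore exactly those of the K-N solution. The angular momentum can be as large as $K^{-1/2}M\sqrt{M\ell}$, so $a/M$ is unrestricted. Part (ii) covers every Kerr field of positive mass, and every rotating K-N black hole field, including the extreme ones.

The bodies are weakly relativistic, and we have not estimated $K$. Unlike the most compact disks of [4], they are not surrounded by ergoregions. For $|Q|\ge M$ we have proved only the energy conditions, and we have not studied stability.
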